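\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Cohomological automorphic representations of $GL_3/\Q$]{A short proof of a power saving for cohomological automorphic representations of $GL_3/\Q$ in the weight aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marshall showed that there are $O(\lambda^{3-4/27+\epsilon})$ cohomological cuspidal automorphic representations of $GL_3/\Q$ with weight $\lambda$ and given level. We give a short proof of this theorem, with the stronger bound $O(\lambda^2)$, by counting polynomial solutions of a $p$-adic differential equation.
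\end{abstract}

\maketitle

\section{Introduction}

This article gives a simple proof of Marshall's bound \cite{Ma2} for the number of cohomological cusp forms on $GL_3/\Q$, and improves its exponent. For an integer $\lambda \ge 1$, write $V_\lambda$ for the irreducible algebraic representation of $GL_3$ of highest weight $(\lambda,0,-\lambda)$. A cuspidal automorphic representation $\pi$ of $GL_3/\Q$ is called cohomological of weight $\lambda$ if $\pi_\infty$ is trivial on the group $Z^+$ of positive scalars and $H^*(\mathfrak{sl}_3, SO(3); \pi_\infty \otimes V_\lambda) \neq 0$. This cohomology is then one dimensional in degrees $2$ and $3$, and zero in the other degrees \cite[Lemme 3.14]{Cl}. We prove the following.

\begin{theorem}
\label{maincusp}
Let $K \subset GL_3(\A_f)$ be compact and open. The set $\cA_\lambda$ of cuspidal automorphic representations of $GL_3/\Q$ that have a nonzero $K$-fixed vector and are cohomological of weight $\lambda$ satisfies $|\cA_\lambda| \ll_K \lambda^2$.
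\end{theorem}

As in \cite{Ma2}, this is a consequence of a bound for group cohomology.

\begin{theorem}
\label{maincoh}
For every congruence subgroup $\Gamma \subset SL_3(\Z)$ and every $i \ge 0$, we have $\dim H^i(\Gamma, V_\lambda) \ll_\Gamma \lambda^2$.
\end{theorem}

Both statements should be compared with $\dim V_\lambda = (\lambda+1)^3$, which is the order of the trivial bound. They contain Theorems 1 and 2 of \cite{Ma2}, where the exponent is $3 - 4/27 + \epsilon$ and $i = 2$. The true order of $|\cA_\lambda|$ is expected to be $\lambda$, which is the contribution of symmetric square lifts; see \cite[Section 1]{Ma2}.

The corresponding problem for $GL_2$ over an imaginary quadratic field is better understood. In weight $d$, the trivial bound $d^2$ was lowered to $d^2/\log d$ by Finis, Grunewald and Tirao \cite{FGT}, to $d^{5/3+\epsilon}$ by Marshall \cite{Ma1}, to $d^{3/2+\epsilon}$ by Hu \cite{Hu}, and to the sharp bound $d$ by Fu \cite{Fu}. Fu's method is to embed an Iwasawa algebra in the central reductions of a completed enveloping algebra, and to count there modulo a power of $p$. The injectivity he needs is a case of a theorem of Ardakov and Wadsley \cite{AW2} on the faithfulness of Verma modules. Guerrero S\'anchez and Souza \cite{GS} extended Fu's bound to non-arithmetic subgroups of products of copies of $SL_2$. They conjectured a saving of the same size for every semisimple group, and reduced this, up to finite index, to a question about single elements of the Iwasawa algebra. More recently, Zehavi \cite{Ze} has used central reductions and \cite{AW2} to bound kernels of Iwasawa operators, with an application to the Chabauty--Kim method.

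These are the works closest to ours. We deduce Theorem \ref{maincoh} from a bound for the kernel of one element of the Iwasawa algebra on $V_\lambda$ (Proposition \ref{kernel}). This deduction follows \cite{BLLS,GS}. What we add is a proof of the kernel bound from two elementary lemmas. Lemma \ref{count} adapts Fu's counting idea to the Weyl algebra, where it becomes a count of monomials in a box. Lemma \ref{nonzero} takes the place of the theorem of Ardakov and Wadsley, and is proved by a congruence for binomial coefficients.

As a result, we need no enveloping algebras and no results from \cite{AW2,Fu}. We also dispense with the main tools of \cite{Ma2}: completed cohomology and its spectral sequence, Banach space duality, the congruence subgroup property, the action of $SL_3(\Q_p)$, and the inductive bounds for invariants in $\F_p$-representations.

\subsection{Proof of Theorem \ref{maincusp} assuming Theorem \ref{maincoh}}

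Shrinking $K$ enlarges $\cA_\lambda$, so we may take $K$ to be the principal congruence subgroup of $GL_3(\widehat{\Z})$ of some level $N \ge 3$. Then $Y = GL_3(\Q) \backslash GL_3(\A) / K Z^+ SO(3)$ is a disjoint union of $\varphi(N)$ copies of $\Gamma(N) \backslash SL_3(\R)/SO(3)$, where $\Gamma(N) \subset SL_3(\Z)$ is the principal congruence subgroup. By a theorem of Borel \cite{B1}, cuspidal cohomology injects into ordinary cohomology, so that
\[
\bigoplus_{\pi \in \cA_\lambda} H^2(\mathfrak{sl}_3, SO(3); \pi_\infty \otimes V_\lambda) \otimes \pi_f^K \hookrightarrow H^2(Y, V_\lambda) \simeq H^2(\Gamma(N), V_\lambda)^{\varphi(N)}.
\]
Every summand on the left is nonzero. Hence $|\cA_\lambda| \le \varphi(N) \dim H^2(\Gamma(N), V_\lambda) \ll_N \lambda^2$.

\section{Proof of Theorem \ref{maincoh}}
\label{sec2}

Here we reduce Theorem \ref{maincoh} to Proposition \ref{kernel}, whose proof occupies Section \ref{sec3}.

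\subsection{Notation}

Fix an odd prime $p$. Let $G_n$ be the kernel of $SL_3(\Z_p) \to SL_3(\Z/p^n)$, and put
\[
G = G_1, \qquad \Lambda = \varprojlim_n \Z_p[G/G_n].
\]
We regard $a \in \Lambda$ as a $\Z_p$-valued measure on $G$. If $\phi$ is a continuous map from $G$ to a $p$-adically complete and separated $\Z_p$-module, then $\phi$ is locally constant modulo each $p^k$, and $\int \phi(g) \, da(g)$ is defined modulo $p^k$ as a finite sum.

The representation $V_\lambda$ is defined over $\Q$, so we may give it $\Q_p$ coefficients without changing the dimensions in Theorem \ref{maincoh}. It is then a $\Lambda$-module, with $av = \int gv \, da(g)$. If $A$ is a matrix over $\Lambda$, and $V$ is a $\Lambda$-module of finite dimension over $\Q_p$, we write $\rk(A|V)$ for the $\Q_p$-rank of $A$ acting on columns with entries in $V$. We let $\N = \{0,1,2,\ldots\}$ and use the usual multi-index notation.

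\subsection{Outline of proof}

The saving in Theorem \ref{maincoh} comes from the following estimate.

\begin{prop}
\label{kernel}
If $a \in \Lambda$ is nonzero, then $\dim \ker(a | V_\lambda) \ll_a \lambda^2$.
\end{prop}

The whole argument has four steps, of which the last three prove the proposition.

\begin{enumerate}[(i)]
\item The cochain complex of $\Gamma$ becomes exact over the skew field of fractions of $\Lambda$. Clearing denominators reduces Theorem \ref{maincoh} to Proposition \ref{kernel}.

\item A nonzero $p$-adic differential operator $D$ in three variables has $O(\lambda^2)$ independent polynomial solutions of degree $O(\lambda)$. The constant depends only on the first nonzero reduction of $D$ modulo a power of $p$.

\item The space $V_\lambda$ consists of such polynomials, and by Taylor's formula $a$ acts on it as a differential operator $D_\lambda$.

\item Modulo a fixed power of $p$, the operators $D_\lambda$ are nonzero and periodic in $\lambda$.
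\end{enumerate}

\subsection{Iwasawa algebras and Betti numbers}
\label{facts}

We shall quote four standard results. None of them involves a varying weight.

\begin{enumerate}[(a)]
\item The ring $\Lambda$ is left and right Noetherian and has no zero divisors \cite[Ch.~7]{DDMS}. It therefore has a skew field of fractions $Q$, and any finite subset of $Q$ has both a common left denominator and a common right denominator.

\item If $M$ is a finitely generated right $\Lambda$-module, then
\[
\lim_{n \to \infty} \frac{\dim_{\Q_p} M \otimes_\Lambda \Q_p[G/G_n]}{|G:G_n|} = \dim_Q M \otimes_\Lambda Q.
\]
This is due to Harris \cite{H}; see also \cite[Thm 2.1]{BLLS}.

\item A torsion free subgroup $\Gamma$ of finite index in $SL_3(\Z)$ has a finite classifying space \cite{BS}.

\item If $\Gamma$ is as in (c), and $\Gamma_n$ is a decreasing sequence of normal subgroups of finite index with trivial intersection, then $\dim H^i(\Gamma_n, \Q) = o(|\Gamma : \Gamma_n|)$ for all $i$. Indeed, the normalized Betti numbers tend to the $L^2$-Betti numbers of $\Gamma$ \cite{Lu}. These vanish because $SL_3(\R)$ has no discrete series (\cite{B2} for cocompact lattices, and hence for all lattices by \cite[Cor.~0.2]{Ga}).
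\end{enumerate}

\subsection{The cochain complex}

Let $\Gamma$ contain $\Gamma(N)$, and choose the odd prime $p$ not to divide $N$. In characteristic zero, restriction to a subgroup of finite index is injective on cohomology. We may therefore assume that $\Gamma = \Gamma(Np)$, which is torsion free. Put $\Gamma_n = \Gamma(Np^n)$. As $SL_3(\Z)$ surjects onto $SL_3(\Z/Np^n)$, the inclusion $\Gamma \subset G$ gives $\Gamma/\Gamma_n \simeq G/G_n$.

By (c), the $\Z[\Gamma]$-module $\Z$ has a finite resolution by free modules of finite ranks $e_i$. Hence there are $e_i \times e_{i-1}$ matrices $A_i$ over $\Z[\Gamma] \subset \Lambda$ (with $e_{-1} = 0$) such that
\begin{equation}
\label{hi}
\dim H^i(\Gamma, V) = e_i \dim V - \rk(A_i|V) - \rk(A_{i+1}|V)
\end{equation}
for every finite dimensional $V$. Let $r_i$ be the rank of $A_i$ over $Q$.

First take $V = \Q_p[G/G_n]$. Applying (b) to $M = \Lambda^{e_i}/A_i \Lambda^{e_{i-1}}$ gives $\rk(A_i|V) = (r_i + o(1)) |G:G_n|$ for each $i$. The left side of (\ref{hi}) is $o(|G:G_n|)$, by Shapiro's lemma and (d). It follows that
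\begin{equation}
\label{exact}
e_i = r_i + r_{i+1}.
\end{equation}

Next take $V = V_\lambda$. Choose matrices $X, Y$ over $Q$ such that $X A_i Y$ is the identity matrix $I$ of size $r_i$. By (a), there are nonzero $a', a'' \in \Lambda$ such that $a'X$ and $Ya''$ have entries in $\Lambda$. Then $(a'X) A_i (Ya'') = aI$ with $a = a'a'' \neq 0$, and Proposition \ref{kernel} gives
\[
\rk(A_i|V_\lambda) \ge r_i \rk(a|V_\lambda) \ge r_i \dim V_\lambda - O(\lambda^2).
\]
Insert this and the same bound for $A_{i+1}$ into (\ref{hi}). The main terms cancel by (\ref{exact}), and Theorem \ref{maincoh} follows.

\section{Kernels of elements of $\Lambda$}
\label{sec3}

We now prove Proposition \ref{kernel}. Write $x = (x_1,x_2,x_3)$ and $\partial_i = \partial/\partial x_i$. Let $R$ be the $p$-adic completion of $\Z_p[x]$, and let $W$ be the $p$-adic completion of the Weyl algebra generated over $\Z_p$ by the $x_i$ and $\partial_i$. Each element of $W$ is uniquely a sum
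\[
\sum_{\alpha, \beta \in \N^3} c_{\alpha\beta} \, x^\alpha \partial^\beta, \qquad c_{\alpha\beta} \in \Z_p, \quad c_{\alpha\beta} \to 0.
\]
The ring $W$ contains $R$, and acts on $R$ and $R[1/p]$. The use of such rings to study $\Lambda$ goes back to Ardakov and Wadsley \cite{AW1}.

\subsection{A lemma on polynomial solutions}

If $D \in W$ is nonzero, write $D = p^k D'$ with $D' \in W \setminus pW$. The reduction of $D'$ modulo $p$ is a finite sum of terms $c \, x^\alpha \partial^\beta$, and we define $\deg D$ to be the largest value of $|\alpha| + |\beta|$ that occurs in it. For $m \ge 1$, let $\cP_m \subset \Q_p[x]$ be the space of polynomials of degree less than $m$ in each variable.

\begin{lemma}
\label{count}
If $D \in W$ is nonzero, the space $S = \{ f \in \cP_m : Df = 0 \}$ has dimension at most $m^2 \deg D$.
\end{lemma}

\begin{proof}
We may assume that $D \notin pW$. Let $\tau : R[1/p] \to \cP_m$ be the projection that deletes all monomials outside $\cP_m$, and define a $\Z_p$-linear map
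\[
\rho : W \to \Hom_{\Q_p}(S, \cP_m), \qquad \rho(E) f = \tau(Ef).
\]
This map kills $WD$. It also kills $x^\alpha \partial^\beta$ unless $(\alpha,\beta)$ lies in the box $B = \{0, \ldots, m-1\}^6$. Its image $M$ is therefore a finitely generated free $\Z_p$-module. We shall compute its rank over $\Q_p$, and bound it modulo $p$.

The $m^6$ operators $\tau x^\alpha \partial^\beta$ with $(\alpha,\beta) \in B$ are linearly independent on $\cP_m$. Indeed, given a nontrivial combination of them with coefficients $c_{\alpha\beta}$, choose an index $\beta$ that occurs with $|\beta|$ minimal. The combination sends $x^\beta$ to $\beta! \sum_\alpha c_{\alpha\beta} x^\alpha \neq 0$. These operators thus form a basis of $\End(\cP_m)$. It follows that $M$ spans $\Hom(S, \cP_m)$ over $\Q_p$, and so
\begin{equation}
\label{rank}
\dim_{\F_p} M/pM = m^3 \dim S.
\end{equation}

Order the monomials $x^\alpha \partial^\beta$ by total degree, and lexicographically within each degree. Let $\gamma \in \N^6$ be the exponent of the largest monomial of $D$ modulo $p$, so that $|\gamma| = \deg D$. Commuting $\partial_i$ past $x_i$ only introduces terms of lower degree, so the largest monomial of $x^\alpha \partial^\beta D$ modulo $p$ has exponent $(\alpha,\beta) + \gamma$. Since $\rho(WD) = 0$, the image in $M/pM$ of any monomial with exponent in $\gamma + \N^6$ is a combination of the images of smaller monomials. By induction, $M/pM$ is spanned by the images of the monomials with exponent in $B \setminus (\gamma + \N^6)$. Such an exponent has $j$th coordinate less than $\gamma_j$ for some $j$, so there are at most $|\gamma| m^5$ of them. Comparing with (\ref{rank}) proves the lemma.
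\end{proof}

\subsection{A polynomial model for $V_\lambda$}

We use the usual realization of $V_\lambda$ on the big Bruhat cell. With $E_{ij}$ denoting the matrix units, put
\[
n(x) = \begin{pmatrix} 1 & x_1 & x_2 \\ 0 & 1 & x_3 \\ 0 & 0 & 1 \end{pmatrix} = \exp(x_3 E_{23}) \exp(x_1 E_{12}) \exp(x_2 E_{13}).
\]
Let $\ell$ be a nonzero linear form on $V_\lambda$ that vanishes on every weight space except the highest. It satisfies $\ell(bv) = (b_{11}/b_{33})^\lambda \ell(v)$ for lower triangular $b$. For $v \in V_\lambda$, define
\[
f_v(x) = \ell(n(x) v).
\]
The weights of $V_\lambda$ have all coordinates in $[-\lambda,\lambda]$, so the action of each root vector $E_{ij}$ on $V_\lambda$ has vanishing $(2\lambda+1)$st power. Hence $f_v \in \cP_{2\lambda+1}$. The products $b \, n(x)$ are Zariski dense in $GL_3$ and $V_\lambda$ is irreducible, so $v \mapsto f_v$ is injective.

Let $g \in G$. The leading principal minors of $n(x) g$ lie in $1 + pR \subset R^\times$. Gaussian elimination over $R$ therefore gives a unique factorization
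\begin{equation}
\label{LU}
n(x) g = b \, n(x \cdot g),
\end{equation}
with $b \in SL_3(R)$ lower triangular and $x \cdot g \in R^3$. Putting $j_g = b_{11}/b_{33}$, we obtain
\begin{equation}
\label{action}
f_{gv}(x) = j_g(x)^\lambda f_v(x \cdot g).
\end{equation}
The factorization (\ref{LU}) is also unique over $R/p^kR$, so modulo $p^k$ its factors depend only on $g$ modulo $p^k$. Comparing with $g = 1$ modulo $p$, we find that
\[
j_g \in 1 + pR, \qquad x \cdot g = x + p u_g \quad \text{with } u_g \in R^3.
\]
Both $j_g$ and $u_g$ are continuous in $g$, and neither depends on $\lambda$.

\subsection{A nonvanishing lemma}

The next lemma says that a nonzero measure modulo $p$ is detected on the orbit of a single point. The idea is that $g$ is determined by a jet of its action along a conic, and that a Kronecker substitution packs this jet into the base $q$ digits of one point.

\begin{lemma}
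\label{nonzero}
Let $a \in \Lambda \setminus p\Lambda$. There are a point $\xi \in \Z_p^3$ and a polynomial $f \in \Q_p[x]$ with $f(\Z_p^3) \subset \Z_p$ such that
\[
\int f(\xi \cdot g) \, da(g) \not\equiv 0 \pmod p.
\]
\end{lemma}

\begin{proof}
For $g \in G$, write $(1,t,t^2) g = (P_0(t), P_1(t), P_2(t))$, so that $P_0 \in 1 + p\Z_p[t]$. The first row of (\ref{LU}) shows that for $i = 1,2$ the $i$th coordinate of $(t,t^2,0) \cdot g$ is
\begin{equation}
\label{jet}
\frac{P_i(t)}{P_0(t)} = \sum_{k \ge 0} c_{i,k}(g) \, t^k,
\end{equation}
where the $c_{i,k} : G \to \Z_p$ are continuous. Let $c : G \to \Z_p^{10}$ be the map with coordinates $c_{i,k}$ for $i = 1,2$ and $0 \le k \le 4$.

We claim that $c$ is injective. Suppose that $c(g) = c(g')$, and let $P_i'$ be the polynomials attached to $g'$. Then $P_i P_0' - P_i' P_0$ is divisible by $t^5$ and has degree at most $4$, so it vanishes. Thus $P_i' = \kappa P_i$ for $i = 0,1,2$, where $\kappa = P_0'/P_0$. Some linear combination of the $P_i$ equals $1$, so $\kappa$ is a polynomial. By symmetry so is $1/\kappa$, and $\kappa$ is constant. Then $g' = \kappa g$, so $\kappa^3 = 1$ and $\kappa \in 1 + p\Z_p$. As $p$ is odd, $\kappa = 1$.

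Since $G$ is compact, it follows that every locally constant function $G \to \F_p$ is the pullback under $c$ of one on $\Z_p^{10}$. By Mahler's theorem, the locally constant functions $\Z_p^{10} \to \F_p$ are spanned by the products of binomial coefficients in the coordinates. As $a \notin p\Lambda$, the residues
\[
I(\beta) = \int \prod_{i=1}^2 \prod_{k=0}^4 \binom{c_{i,k}(g)}{\beta_{i,k}} \, da(g) \bmod p, \qquad \beta \in \N^{10},
\]
are not all zero. Order $\N^{10}$ lexicographically, listing the coordinates as $\beta_{1,4}, \ldots, \beta_{1,0}$, $\beta_{2,4}, \ldots, \beta_{2,0}$. This is a well-ordering, so there is a least $\alpha$ with $I(\alpha) \neq 0$. Let $q \ge p$ be a power of $p$ larger than every $\alpha_{i,k}$, and define
\[
m_i = \sum_{k=0}^4 \alpha_{i,k} q^k < q^5, \qquad \xi = (q,q^2,0), \qquad f(x) = \binom{x_1}{m_1} \binom{x_2}{m_2}.
\]

For $y \in \Z_p$, consider the series $(1+T)^y = \sum_m \binom{y}{m} T^m$ in $\F_p[[T]]$. Using (\ref{jet}) at $t = q$ and the identity $(1+T)^{q^k} = 1 + T^{q^k}$, we get
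\[
(1+T)^{(\xi \cdot g)_i} \equiv \prod_{k=0}^4 (1 + T^{q^k})^{c_{i,k}(g)} \pmod{T^{q^5}}.
\]
Take the coefficient of $T^{m_i}$, multiply the results for $i = 1,2$, and integrate. This gives
\begin{equation}
\label{digits}
\int f(\xi \cdot g) \, da(g) \equiv \sum_\beta I(\beta) \pmod p,
\end{equation}
where $\beta$ runs over the solutions in $\N^{10}$ of $\sum_k \beta_{i,k} q^k = m_i$ for $i = 1,2$. The $\alpha_{i,k}$ are the base $q$ digits of $m_i$, which are obtained greedily starting from the top. Hence $\alpha$ is the lexicographically largest solution. By the minimality of $\alpha$, all other terms in (\ref{digits}) vanish, and the sum is $I(\alpha) \neq 0$.
\end{proof}

\subsection{Proof of Proposition \ref{kernel}}

After dividing $a$ by a power of $p$, we may assume that $a \notin p\Lambda$. Define
\[
D_\lambda = \sum_{\beta \in \N^3} \frac{p^{|\beta|}}{\beta!} \left( \int j_g^\lambda \, u_g^\beta \, da(g) \right) \partial^\beta.
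\]
The integrals lie in $R$, and $p^{|\beta|}/\beta!$ has valuation at least $|\beta|/2$ because $p$ is odd. Thus $D_\lambda \in W$. For any polynomial $F \in \Q_p[x]$, Taylor's formula for $F(x + pu_g)$ gives
\begin{equation}
\label{taylor}
(D_\lambda F)(x) = \int j_g(x)^\lambda F(x \cdot g) \, da(g).
\end{equation}
In particular $D_\lambda f_v = f_{av}$, by (\ref{action}). So $v \mapsto f_v$ embeds $\ker(a|V_\lambda)$ in the kernel of $D_\lambda$ on $\cP_{2\lambda+1}$.

Let $\xi$ and $f$ be given by Lemma \ref{nonzero}, and fix $k \ge 0$ with $p^k f \in \Z_p[x]$. As $j_g \in 1 + pR$, equation (\ref{taylor}) shows that $(D_\lambda f)(\xi)$ is a unit for every $\lambda$. If $D_\lambda$ lay in $p^{k+1} W$, then $D_\lambda f$ would lie in $pR$. Hence $D_\lambda \notin p^{k+1} W$, and $\deg D_\lambda$ is determined by the class of $D_\lambda$ modulo $p^{k+1}$. Since $j_g^{p^k} \in 1 + p^{k+1} R$, this class depends only on $\lambda$ modulo $p^k$. Therefore $C = \max_\lambda \deg D_\lambda$ is finite, and Lemma \ref{count} gives
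\[
\dim \ker(a|V_\lambda) \le C (2\lambda+1)^2.
\]
This proves Proposition \ref{kernel}, and with it Theorems \ref{maincusp} and \ref{maincoh}. \qed

\end{document}
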